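\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\usepackage[margin=1.3in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{prooftitle}[1]{\par\noindent\textsc{Proof #1}\par\noindent}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\title{On Pointwise Adaptation of\\ Multivariate Convex Least Squares at Flat Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimensions in which the convex least squares estimator (LSE) attains the $n^{-1/2}$ rate at points near which the truth is affine. The main tool is a local version of Marshall's lemma, valid in every dimension $d$ and for every convex truth. It bounds the error at such a point by the discrepancy of the noise over convex sets. For $d\le2$ this gives the $n^{-1/2}$ rate for the LSE and its gradient, whatever the truth does elsewhere. For $d=3$ the same rate holds for piecewise affine functions on polytopes, but fails for affine functions on a ball. For $d\ge4$ it fails on every domain, and the worst-case rate is exactly $n^{-2/(d+1)}$. The upper bounds also hold for the log-concave maximum likelihood estimator.
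\end{abstract}

\tableofcontents

\section{Introduction}

Estimators defined by a convexity constraint need no tuning, and they often become more accurate where the truth is simple. In one dimension this is well understood. The convex least squares estimator (LSE) converges at rate $n^{-2/5}$ at a point of positive curvature \citep{GJW2001}. \citet{CW2016} proved that it converges at rate $n^{-1/2}$ inside any interval on which the truth is linear, whatever the truth does outside that interval.

For functions of $d\ge2$ variables, the published results known to us concern consistency \citep{SS2011,LG2012} and global risk \citep{HW2016,KGGS2024}. Call $x_0$ a \emph{flat point} if the truth is affine in a neighborhood of $x_0$. The error is convex near a flat point, so a global $L^2$ bound gives a pointwise bound there. Under their respective assumptions, the last two papers yield in this way the following rates on polytopes, for $d\le3$:
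\begin{itemize}
\item[1.] $n^{-2/(d+4)}$ up to logarithmic factors, for a general convex truth;
\item[2.] $n^{-1/2}$ times a power of $\log n$, if the truth is piecewise affine on the whole domain.
\end{itemize}
In the plane, the first of these is $n^{-1/3}$. This leaves open whether the multivariate LSE can exploit flatness locally, and whether it ever attains the parametric rate. We answer both questions.

We prove that the error at a flat point is at most a constant times the largest noise sum over a convex set, divided by $n$. The inequality is deterministic and needs nothing of the truth away from the point except convexity. It gives the rate $n^{-1/2}$ for $d\le2$, the rate $n^{-1/2}\log n$ for $d=3$, and the rate $n^{-2/(d+1)}$ for $d\ge4$. The first is the parametric rate, and we show that the last is attained on a ball. In dimension three the answer depends on the geometry. The rate is $n^{-1/2}$ for piecewise affine functions on polytopes. At the center of a ball, by contrast, the LSE underestimates an affine function by at least a constant times $(\log\log n/n)^{1/2}$. For $d\ge4$ the parametric rate fails on every domain. The upper bounds carry over to the log-concave maximum likelihood estimator (MLE).

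The strategy comes from \citet{CW2016}. They bound the integrated error by a version of Marshall's lemma \citep{Marshall1970,DRW2007,BR2008}, and use convexity on the linear piece to turn this into a pointwise bound. Those versions of Marshall's lemma rest on identities that hold at the knots of a univariate estimator. We replace the knots by a perturbation that moves each supporting hyperplane of the estimator separately (Lemma~\ref{Lem:perturb}). For piecewise affine functions we also use a truncation that appears in the appendix of \citet{CW2016}, where it bounds their limit process from below.

Several other works are closely related. \citet{GS2017} treat the classical univariate LSE when the truth is linear, and \citet{GS2018} survey the area. \citet{KGS2018} prove a Marshall-type inequality for the univariate log-concave MLE, and with it total variation bounds at log-affine densities. For the multivariate MLE, \citet{KS2016} give worst-case Hellinger rates. \citet{FGKS2021} give rates that are parametric up to logarithmic factors for piecewise log-affine densities when $d\le3$. The discrepancy over convex sets was studied by \citet{Dudley1982}, and was used to bound the global risk of the MLE by \citet{CDSS2018} and \citet{KDR2019}. The effect of a curved boundary on global risk is a theme of \citet{HW2016}, and \citet{KGGS2024} show that $L^2$ adaptation is no longer parametric for $d\ge5$.

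Two questions remain open. We do not identify the limit distribution in the cases where the rate is $n^{-1/2}$. Also, for the three-dimensional ball our upper and lower bounds differ by a logarithmic factor.

Section~\ref{Sec:reg} treats regression. It gives the local inequality, the resulting rates, the polyhedral case and the lower bounds, in that order. Section~\ref{Sec:dens} treats log-concave densities. The empirical process bounds are proved in the appendices.

\section{Estimation of a regression function}
\label{Sec:reg}

Let $\Omega\subset\RR^d$ be a nonempty bounded open convex set and let $r_0:\Omega\to\RR$ be convex. We observe $Y_i=r_0(X_i)+\epsilon_i$ for $i=1,\dots,n$. Except in Section~\ref{Sec:marshall}, we assume the following.
\begin{enumerate}[(i)]
\item The $X_i$ are independent and identically distributed (IID) with law $P$, whose density on $\Omega$ lies between constants $0<p_-\le p_+<\infty$.
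\item The $\epsilon_i$ are IID and independent of the $X_i$, with $\EE\epsilon_1=0$ and $\EE e^{c|\epsilon_1|}<\infty$ for some $c>0$.
\end{enumerate}
An LSE $\hat r_n$ is a minimizer of $\sum_i\{Y_i-r(X_i)\}^2$ over convex $r:\Omega\to\RR$. Only its values at the design points are unique \citep{SS2011}. Our statements hold for all minimizers simultaneously, with outer probability where needed. Write
\[
\PP_n=\frac1n\sum_{i=1}^n\delta_{X_i},\qquad \nu_n=\frac1n\sum_{i=1}^n\epsilon_i\delta_{X_i},\qquad
\Delta_n=\sup_{K\text{ convex}}|\nu_n(K)|.
\]
We write $\mu(f)$ or $\mu f$ for $\int f\,d\mu$, and $f_-=\max(-f,0)$. The volume of a set $A$ is $|A|$, $B(x,\rho)$ is a closed ball, and $B_t=B(0,t)$. Positive constants $c,C$ may change from line to line.

Differentiating the criterion along the segment from $\hat r_n$ to any convex $\varphi$ gives
\begin{equation}\label{Eq:VI}
\PP_n\{(r_0-\hat r_n)(\varphi-\hat r_n)\}\le-\nu_n(\varphi-\hat r_n).
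\end{equation}
This is the only property of the LSE that we use.

\subsection{A local version of Marshall's lemma}
\label{Sec:marshall}

Say that a measure $\mu$ is \emph{$(\kappa,\tau)$-dense} in $B(x_0,\rho)$ if $\mu(B(y,t\rho))\ge\kappa t^d$ whenever $t\ge\tau$ and $B(y,t\rho)\subset B(x_0,\rho)$. Here $\kappa>0$.

\begin{thm}[Local Marshall inequality]\label{Thm:marshall}
Let $n\ge3$, let $X_1,\dots,X_n\in\Omega$ be distinct, and let $\epsilon_1,\dots,\epsilon_n$ be any real numbers. Suppose that $\PP_n$ is $(\kappa,1/(64\log n))$-dense in $B(x_0,\rho)\subset\Omega$. For an affine function $\ell$, put $\eta=\sup_{B(x_0,\rho)}|r_0-\ell|$. Then
\[
\sup_{B(x_0,\rho/2)}|\hat r_n-r_0|\le C(\Delta_n+\eta),
\]
where $C$ depends only on $d$, $\kappa$ and $\operatorname{diam}(\Omega)/\rho$.
\end{thm}

The proof uses two lemmas on convex functions and one elementary fact. Suppose that an affine function $a$ satisfies $a\le M$ on $B_s$, and let $\delta=s-t>0$. Moving a distance $\delta$ along the gradient shows that
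\begin{equation}\label{Eq:slope}
a\le M-\delta|\nabla a|\quad\text{on }B_t.
\end{equation}
In particular, a convex function bounded in absolute value by $M$ on $B_s$ has subgradients of norm at most $2M/\delta$ on $B_t$.

The first lemma supplies the competitor for \eqref{Eq:VI}. It never moves the estimator in the wrong direction, and it changes only small values.

\begin{lem}[Perturbation]\label{Lem:perturb}
Let $0<t<s\le1$, $\delta=s-t$ and $M>0$. Let $D\supset B_s$ be convex. Let $u,u_0:D\to\RR$ be convex, with subgradients at every point of $D$, and suppose that $|u|,|u_0|\le M$ on $B_s$. Then there is a convex function $\tilde u\le\max(u,u_0)$ on $D$ such that:
\begin{enumerate}[(a)]
\item $(u_0-u)(\tilde u-u)\ge0$ on $D$;
\item $(u_0-u)(\tilde u-u)\ge\frac12(u_0-u)^2$ on $B_t$;
\item if $\tilde u(y)\ne u(y)$, then $|u(y)|$ and $|\tilde u(y)|$ are at most $6M(1+|y|)/\delta$.
\end{enumerate}
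\end{lem}

\begin{prooftitle}{of Lemma~\ref{Lem:perturb}}
For $x\in D$, choose affine minorants $a_x$ of $u$ and $b_x$ of $u_0$ that are exact at $x$. Put $L=4M/\delta$, and call $x$ \emph{steep} if $|\nabla a_x|>L$. Define
\[
\theta_x=\begin{cases}0&\text{if $x$ is steep},\\ L/\{2\max(L,|\nabla b_x|)\}&\text{otherwise},\end{cases}
\qquad c_x=(1-\theta_x)a_x+\theta_xb_x,\qquad \tilde u=\sup_{x\in D}c_x.
\]
Then $\tilde u$ is convex and $\tilde u\le\max(u,u_0)$.

(a) If $u(y)\ge u_0(y)$, the last inequality gives $\tilde u(y)\le u(y)$. If $u(y)\le u_0(y)$, then $\tilde u(y)\ge c_y(y)\ge u(y)$.

(b) Let $y\in B_t$. By \eqref{Eq:slope}, $|\nabla a_y|$ and $|\nabla b_y|$ are at most $2M/\delta$. Hence $\theta_y=1/2$ and $\tilde u(y)\ge\{u(y)+u_0(y)\}/2$. This proves (b) when $u(y)\le u_0(y)$.

Otherwise $G=u(y)-u_0(y)\in(0,2M]$, and we must show that $c_x(y)\le u(y)-G/2$ for every $x$. If $\theta_x=1/2$, this follows from $a_x\le u$ and $b_x\le u_0$. If $x$ is steep, \eqref{Eq:slope} gives $c_x(y)\le-3M\le u(y)-G$. In the remaining case $x$ is not steep and $|\nabla b_x|>L$. Then \eqref{Eq:slope} gives
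\[
b_x(y)-u(y)\le2M-\delta|\nabla b_x|\le-\delta|\nabla b_x|/2,
\]
so that
\[
c_x(y)\le u(y)+\theta_x\{b_x(y)-u(y)\}\le u(y)-L\delta/4=u(y)-M\le u(y)-G/2.
\]

(c) We have $u\ge a_0$ and $\tilde u\ge c_0=(a_0+b_0)/2$. So both $u(y)$ and $\tilde u(y)$ are at least $-M-2M|y|/\delta$. If $x$ is not steep, then $a_x$ and $c_x$ are at most $M$ at the origin and have gradients of norm at most $3L/2$. Their values at $y$ are therefore at most $M+6M|y|/\delta$.

If $\tilde u(y)>u(y)$, steep points do not affect the supremum defining $\tilde u(y)$, so $u(y)<\tilde u(y)\le M+6M|y|/\delta$. If $\tilde u(y)<u(y)$, then $y$ is not steep, so $\tilde u(y)<u(y)=a_y(y)\le M+6M|y|/\delta$.
\end{prooftitle}

Property (c) makes the noise term small. Let $Q\subset B_R$ be convex and put $T=6M(1+R)/\delta$. On $Q\cap D$,
\[
\tilde u-u=\int_{-T}^T\big(\one_{\{u\le z\}}-\one_{\{\tilde u\le z\}}\big)\,dz.
\]
All the sublevel sets are convex. Hence, for any finite signed measure $\nu$,
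\begin{equation}\label{Eq:layer}
\big|\nu\{(\tilde u-u)\one_{Q\cap D}\}\big|\le\frac{24M(1+R)}{\delta}\sup_{K\subset Q\text{ convex}}|\nu(K)|.
\end{equation}

\begin{lem}[From integrals to suprema]\label{Lem:sup}
Let $\mu$ be $(\kappa,\tau)$-dense in $B_1$. Let $0<t<s\le1$ with $\delta=s-t\ge4\tau$. Then every convex $u:B_1\to\RR$ satisfies
\[
\sup_{B_t}|u|\le3\kappa^{-1}(4/\delta)^d\,\mu(|u|\one_{B_s}).
\]
\end{lem}

\begin{prooftitle}{of Lemma~\ref{Lem:sup}}
Write $3A$ for the right side. Let $y\in B_{t+\delta/2}$. By convexity, $u\ge u(y)$ on one half of $B(y,\delta/2)$, and that half contains a ball of radius $\delta/4$. Hence $u(y)\le A$. Now let $y\in B_t$. Some $z\in B(y,\delta/4)$ has $|u(z)|\le A$, and $2z-y\in B_{t+\delta/2}$. Thus $u(y)\ge2u(z)-u(2z-y)\ge-3A$.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:marshall}}
We may take $x_0=0$ and $\rho=1$. Let $u=\hat r_n-\ell$, $u_0=r_0-\ell$, $g=u-u_0$ and $E=\Delta_n+\eta$.

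We start with a crude bound. Singletons are convex, so $|\epsilon_i|\le n\Delta_n$. Taking $\varphi=r_0$ in \eqref{Eq:VI} gives $\PP_ng^2\le\nu_ng$, and hence $(\PP_ng^2)^{1/2}\le n\Delta_n$. By Lemma~\ref{Lem:sup},
\begin{equation}\label{Eq:crude}
\eta+\sup_{B_{3/4}}|u|\le CnE.
\end{equation}
This settles the case $E=0$, so assume $E>0$.

Put $t_j=3/4-2^{-j-2}$, $t_j'=(t_j+t_{j+1})/2$ and $m_j=\eta+\sup_{B_{t_j}}|u|$. We may assume $m_0>0$. Apply Lemma~\ref{Lem:perturb} with $D=\Omega$, $(t,s)=(t_j',t_{j+1})$ and $M=m_{j+1}$, and take $\varphi=\tilde u+\ell$ in \eqref{Eq:VI}. By (a), (b) and \eqref{Eq:layer},
\begin{equation}\label{Eq:energy}
\PP_n\big(g^2\one_{B_{t_j'}}\big)\le C2^jm_{j+1}\Delta_n.
\end{equation}
Let $J=\lceil\log_2\log n\rceil$. For $j<J$ we have $(t_j'-t_j)/4=2^{-j-6}\ge1/(64\log n)$, so Lemma~\ref{Lem:sup} applies to the pair $(t_j,t_j')$. We combine it with \eqref{Eq:energy}, the Cauchy--Schwarz inequality and the bound $\eta\le(m_{j+1}E)^{1/2}$. The result is
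\begin{equation}\label{Eq:iter}
m_j/E\le C2^{(d+1)j}(m_{j+1}/E)^{1/2}.
\end{equation}
We iterate this inequality, as is customary in elliptic regularity theory \citep{Giaquinta1983}. Since $\sum_j(1+j)2^{-j}<\infty$,
\[
m_0/E\le C(m_J/E)^{2^{-J}}\le C(Cn)^{1/\log n}\le C,
\]
where the second step uses \eqref{Eq:crude}. Finally, $\sup_{B_{1/2}}|g|\le m_0$.
\end{prooftitle}

\subsection{Rate of convergence}

For $m>0$ define
\[
\gamma(m)=\begin{cases}m^{-1/2}&\text{if }d\le2,\\ m^{-1/2}\log(e+m)&\text{if }d=3,\\ m^{-2/(d+1)}&\text{if }d\ge4.\end{cases}
\]

\begin{thm}[Rate at flat points]\label{Thm:rate}
Suppose that $r_0$ is convex on $\Omega$ and affine on an open set $G\subset\Omega$. For every compact $A\subset G$,
\begin{equation}\label{Eq:rate}
\sup_{x\in A}\Big\{|\hat r_n(x)-r_0(x)|+\sup_{q\in\partial\hat r_n(x)}|q-\nabla r_0(x)|\Big\}=O_p(\gamma(n)).
\end{equation}
The bound is uniform over all such $r_0$.
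\end{thm}

\begin{prooftitle}{of Theorem~\ref{Thm:rate}}
Cover $A$ by finitely many balls $B(x,\rho/4)$ with $B(x,\rho)\subset G$. Balls form a Vapnik--Chervonenkis (VC) class, so $\PP_n-P=O_p(n^{-1/2})$ uniformly over them. Hence the density condition of Theorem~\ref{Thm:marshall} holds in each $B(x,\rho)$, for a fixed $\kappa$, with probability tending to one. Lemma~\ref{Lem:sets} gives $\EE\Delta_n\le C\gamma(n)$. Apply Theorem~\ref{Thm:marshall} with $\eta=0$, and use \eqref{Eq:slope} for the subgradients.
\end{prooftitle}

For $d\le2$, Assumption (ii) can be weakened to mean zero and finite variance. Indeed, the bracketing integral for convex sets then converges, and Theorem~2.14.2 of \citet{VW1996} gives $\EE\Delta_n=O(n^{-1/2})$.

\subsection{The polyhedral case}
\label{Sec:poly}

Now let $\Omega$ be the interior of a polytope, and let $r_0$ be a maximum of finitely many affine functions. Up to a null set, $\Omega$ splits into open polytopes $\Omega_1,\dots,\Omega_k$ on which $r_0$ is affine. We call these the \emph{pieces}. In this setting the logarithm in dimension three can be removed.

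\begin{thm}[Parametric rate on polytopes]\label{Thm:poly}
Let $d\le3$. Then
\[
\PP_n|\hat r_n-r_0|=O_p(n^{-1/2})\qquad\text{and}\qquad\sup_\Omega(\hat r_n-r_0)_-=O_p(n^{-1/2}).
\]
Moreover, \eqref{Eq:rate} holds with $n^{-1/2}$ in place of $\gamma(n)$ for every compact $A\subset\bigcup_j\Omega_j$.
\end{thm}

We first cut the pieces into cells. Each closed piece is a finite union of simplices. Barycentric coordinates show that every point of a simplex has a relative neighborhood that is a parallelepiped contained in the simplex. By compactness, each closed piece is therefore a finite union of parallelepipeds. Identify each of these with $[0,1]^d$. Its \emph{cells} are the products of intervals of the forms $[2^{-i-1},2^{-i}]$ and $[1-2^{-i},1-2^{-i-1}]$, $i\ge1$.

Write $\lambda Q$ for the dilate of a cell $Q$ about its center. The cells cover $\Omega$ up to a null set, each $3Q$ lies in a closed piece, and
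\begin{equation}\label{Eq:cells}
\sum_Q|Q|^a<\infty\quad\text{for every }a>0.
\end{equation}
Call $Q$ \emph{large} if $|Q|\ge n^{-1/4}$. For $b\ge1$, let $\mathcal H_n(b)$ be the class of functions $h:\Omega\to[-1,\infty]$ that are convex on each piece and satisfy $h\le b/|Q|$ on $2Q$ for every large cell $Q$. The next result is proved in Appendix I.

\begin{prop}\label{Prop:W}
If $d\le3$, then $W_n(b):=\sup_{h\in\mathcal H_n(b)}|\nu_n(h_-)|=O_p(n^{-1/2})$ for each $b$.
\end{prop}

\begin{prooftitle}{of Theorem~\ref{Thm:poly}}
Let $g=\hat r_n-r_0$ and $S=\PP_n|g|$. The function $g$ is convex on each piece. The following two bounds hold with probability tending to one.

First, fix a ball in each piece. By Lemma~\ref{Lem:sup} and \eqref{Eq:slope}, both $g$ and its subgradients are at most $CS$ in norm at the centers of these balls. The supporting hyperplanes at the centers then give $g\ge-C_1S$ on $\Omega$.

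Second, let $Q$ be large and $x\in2Q$. Among the translates of $\frac12Q$ with a vertex at $x$, one lies in the half-space where a supporting affine function of $g$ at $x$ is at least $g(x)$. This translate is contained in $3Q$. By the VC property of parallelepipeds, its $\PP_n$-measure is at least $c|Q|$, uniformly in $x$ and $Q$. Hence $g(x)\le CS/|Q|$.

If $S>0$, it follows that $g/(C_1S)\in\mathcal H_n(b)$ for a constant $b$. Now take $\varphi=\max(\hat r_n,r_0)$ in \eqref{Eq:VI}. Since $\varphi-\hat r_n=g_-$,
\[
\PP_ng_-^2\le-\nu_n(g_-)\le C_1SW_n(b).
\]
The choices $\varphi=\hat r_n\pm1$ give $\PP_ng=\nu_n(1)$. Therefore
\[
S=\PP_ng+2\PP_ng_-\le|\nu_n(1)|+2\{C_1SW_n(b)\}^{1/2},
\]
and so $S\le2|\nu_n(1)|+4C_1W_n(b)=O_p(n^{-1/2})$. The other claims follow from $g\ge-C_1S$, Lemma~\ref{Lem:sup} and \eqref{Eq:slope}.
\end{prooftitle}

\subsection{Failure of the parametric rate}

The restrictions on dimension and geometry above are necessary. Let $x_c=\EE X_1$.

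\begin{thm}[Lower bounds]\label{Thm:lower}
Suppose that $r_0$ is affine on $\Omega$ and that $\epsilon_1\sim N(0,\sigma^2)$ with $\sigma>0$. There is $c>0$ such that, with probability tending to one,
\[
\hat r_n(x_c)-r_0(x_c)\le-c\lambda_n
\]
in each of the following cases:
\begin{enumerate}[(A)]
\item $d=3$, $\Omega$ is a ball, and $\lambda_n=(\log\log n/n)^{1/2}$;
\item $d\ge4$, $\Omega$ is arbitrary, and $\lambda_n=(\log\log n/n)^{1/2}$;
\item $d\ge4$, $\Omega$ is a ball, and $\lambda_n=n^{-2/(d+1)}$.
\end{enumerate}
\end{thm}

Case (C) shows that Theorem~\ref{Thm:rate} is sharp for every $d\ge4$. Case (A), compared with Theorem~\ref{Thm:poly}, shows that in dimension three the shape of the boundary affects the rate at an interior point. The proof uses the following bound from Appendix II.

\begin{prop}\label{Prop:V}
Let $V_n$ be the supremum of $\nu_n(\psi)$ over convex $\psi:\Omega\to[-1,1]$. In each case of Theorem~\ref{Thm:lower}, $V_n\ge c\lambda_n$ with probability tending to one.
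\end{prop}

\begin{prooftitle}{of Theorem~\ref{Thm:lower}}
The error $g=\hat r_n-r_0$ is convex on $\Omega$. Taking $\varphi=\hat r_n+\psi$ in \eqref{Eq:VI} gives $\PP_n(g\psi)\ge\nu_n(\psi)$ for convex $\psi$, with equality for affine $\psi$. In particular, $\PP_n|g|\ge V_n$.

Let $a$ be a supporting affine function of $g$ at the sample mean $\bar X$, and put $H=\PP_n(g-a)\ge0$. Then $g(\bar X)=\PP_na=\nu_n(1)-H$. With probability tending to one, every affine function $a'$ satisfies
\[
\sup_\Omega|a'|^2\le C\PP_n(a'^2)\qquad\text{and}\qquad|\nu_n(a')|\le\xi_n\sup_\Omega|a'|,
\]
where $\xi_n=O_p(n^{-1/2})$. Since $g-a\ge0$,
\[
\PP_n(a^2)=\nu_n(a)-\PP_n\{a(g-a)\}\le(\xi_n+H)\sup_\Omega|a|.
\]
Thus $\PP_n|g|\le H+\sup_\Omega|a|\le C(H+\xi_n)$, which gives
\[
g(\bar X)\le-c\,\PP_n|g|+O_p(n^{-1/2}).
\]
By Lemma~\ref{Lem:sup} and \eqref{Eq:slope}, $g$ is Lipschitz near $x_c$ with constant $C\PP_n|g|$. As $\bar X\to x_c$ in probability, the last display also holds at $x_c$, with $c$ halved. The result follows from Proposition~\ref{Prop:V}, since $n^{-1/2}=o(\lambda_n)$.
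\end{prooftitle}

\section{Estimation of a log-concave density}
\label{Sec:dens}

In this section $X_1,\dots,X_n$ are IID with law $P$ and log-concave density $f_0$ on $\RR^d$, and $\nu_n=\PP_n-P$. Let $\hat f_n$ be the log-concave MLE and let $D_n$ be the convex hull of the sample. We use three known facts.
\begin{enumerate}[(1)]
\item For $n>d$, the MLE almost surely exists and is unique. It vanishes off $D_n$, its logarithm is concave and piecewise affine on $D_n$, and it maximizes $\PP_n\log f-\int f$ over log-concave functions $f$ \citep{CSS2010}.
\item Almost surely, $\int|\hat f_n-f_0|\to0$ \citep{CS2010}. Consequently $\hat f_n\to f_0$ uniformly on compact subsets of the interior of the support \citep{SHD2011}.
\item There are $\alpha\in\RR$ and $\beta>0$ with $f_0(x)\le e^{\alpha-\beta|x|}$ for all $x$ \citep{CS2010}.
\end{enumerate}
Suppose that $w$ is bounded and that $\log\hat f_n+w$ is concave on $D_n$. Differentiating the criterion in (1) gives $\PP_nw\le\int w\hat f_n$. Equivalently,
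\begin{equation}\label{Eq:VI2}
\int_{D_n}w\,(f_0-\hat f_n)\le-\nu_n(w\one_{D_n}).
\end{equation}
This takes the place of \eqref{Eq:VI}.

\subsection{Rate of convergence}

The next theorem allows the support to be unbounded.

\begin{thm}[Rate at log-affine points]\label{Thm:lc}
Suppose that $f_0$ is positive and $\log f_0$ is affine on an open set $G$. For every compact $A\subset G$,
\[
\sup_A|\hat f_n-f_0|=O_p(\gamma(n)).
\]
In particular, the rate is $n^{-1/2}$ for $d\le2$.
\end{thm}

\begin{prooftitle}{of Theorem~\ref{Thm:lc}}
By compactness and affine equivariance, we may assume that $B_1\subset G$ and $A=B_{1/2}$. Let $\ell$ be the affine function equal to $-\log f_0$ on $B_1$. On $D_n$, put $u=-\log\hat f_n-\ell$ and $u_0=-\log f_0-\ell$. Both have subgradients throughout $D_n$, because $u$ is polyhedral and $D_n$ lies almost surely in the interior of the support. By (2), we may work on the event that $B_1\subset D_n$ and $|u|\le1$ on $B_1$. There $|f_0-\hat f_n|\ge c|u|$ on $B_1$.

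Partition $\RR^d$ into half-open unit cubes $Q$, and set
\[
\Delta_n^*=\sum_Q\Big(1+\sup_{y\in Q}|y|\Big)\sup_{K\subset Q\text{ convex}}|\nu_n(K)|.
\]
For bounded $v$ we have $v\gamma(nv)\le Cv^{1/2}\gamma(n)$. So Lemma~\ref{Lem:sets} and (3) give $\EE\Delta_n^*\le C\gamma(n)$.

Define $t_j$, $t_j'$ and $m_j$ as in the proof of Theorem~\ref{Thm:marshall}, with $\eta=0$. Apply Lemma~\ref{Lem:perturb} on $D_n$ as we did there, and take $w=u-\tilde u$ in \eqref{Eq:VI2}. The differences $f_0-\hat f_n$ and $u-u_0$ have the same sign. By (a) and (b), the integrand in \eqref{Eq:VI2} is therefore nonnegative on $D_n$ and at least $cu^2$ on $B_{t_j'}$. Summing \eqref{Eq:layer} over the cubes gives
\[
\int_{B_{t_j'}}u^2\le C2^jm_{j+1}\Delta_n^*.
\]
Lemma~\ref{Lem:sup} applies to Lebesgue measure with $\tau=0$. Hence \eqref{Eq:iter} holds for every $j$, with $E=\Delta_n^*>0$. Since $m_j\le1$, we may let the number of iterations tend to infinity, and we obtain $m_0\le C\Delta_n^*$.
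\end{prooftitle}

\subsection{The polyhedral case}

\begin{thm}[Total variation rate]\label{Thm:tv}
Let $d\le3$. Suppose that the support of $f_0$ is a polytope with interior $\Omega$, and that $\log f_0$ is a minimum of finitely many affine functions on $\Omega$. Then
\[
\int|\hat f_n-f_0|=O_p(n^{-1/2}).
\]
Moreover, $\sup_A|\hat f_n-f_0|=O_p(n^{-1/2})$ for every compact set $A$ on a neighborhood of which $\log f_0$ is affine.
\end{thm}

\begin{prooftitle}{of Theorem~\ref{Thm:tv}}
Define pieces and cells from $\log f_0$ as in Section~\ref{Sec:poly}. Proposition~\ref{Prop:W} remains valid for the present $\nu_n$ (see Appendix I). Let $S=\int|\hat f_n-f_0|$ and $g=\log(f_0/\hat f_n)$. Then $g$ takes values in $(-\infty,\infty]$ and is convex on each piece. The bounds below hold with probability tending to one.

On any fixed closed ball in a piece, (2) gives $|g|\le1$, so the integral of $|g|$ over the ball is at most $CS$. As in the proof of Theorem~\ref{Thm:poly}, we deduce that $g\ge-C_1S$ on $\Omega$. By (2), $C_1S\le1$. Hence $S=2P(e^{g_-}-1)\le4Pg_-$.

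Take $w=-g_-$ in \eqref{Eq:VI2}. This is allowed because $\log\hat f_n-g_-=\min(\log\hat f_n,\log f_0)$. We get
\begin{equation}\label{Eq:tv}
S^2/16\le Pg_-^2\le P\{g_-(e^{g_-}-1)\}\le\nu_n(g_-).
\end{equation}
On each of the $k$ pieces, $g_-$ is an integral of indicators of convex sets over a range of length $C_1S$. So the right side of \eqref{Eq:tv} is at most $kC_1S\sup_K|\nu_n(K)|$. By Lemma~\ref{Lem:sets}, $S=O_p(\gamma(n))=o_p(n^{-1/4})$.

Now let $Q$ be large, and let $x\in2Q$ have $g(x)>0$. Separate $x$ from the convex set of points of its piece where $g<g(x)$. This shows that $g\ge g(x)$ almost everywhere on a translate of $\frac12Q$ inside $3Q$. Hence $S\ge c|Q|(1-e^{-g(x)})$. Since $S/|Q|=o_p(1)$ uniformly over large cells, $g(x)\le CS/|Q|$.

Thus $g/(C_1S)\in\mathcal H_n(b)$ for a constant $b$, and \eqref{Eq:tv} gives $S\le16C_1W_n(b)=O_p(n^{-1/2})$. The last claim follows from Lemma~\ref{Lem:sup}.
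\end{prooftitle}

\section{Appendices: proofs}

\subsection{Appendix I: maximal inequalities}

Here $\nu_n$ is either the noise measure of Section~\ref{Sec:reg} or $\PP_n-P$. We use the following published results.

\begin{enumerate}
\item[(E1)] Let $d'=\max(d,2)$ and $\lambda\in(0,1]$. There are at most $\exp(C\lambda^{-(d'-1)/2})$ pairs of sets $L\subset U$ with $|U\setminus L|\le\lambda$ such that every convex subset of a given cube lies between the members of one pair.
\item[(E2)] The convex functions on a given cube that are bounded by $A$ and $A$-Lipschitz have uniform metric entropy at most $C(A/u)^{d/2}$ at scale $u$.
\item[(E3)] Let $\Phi$ be a class of functions with values in $[-1,1]$ that vanish off a fixed set of $P$-measure at most $v$. Suppose that $\Phi$ is covered by $e^{H(u)}$ brackets of $L^2(P)$-width $u\sqrt v$, and put $I=\int_0^1\{1+H(u)\}^{1/2}du$. Then
\[
\EE\sup_{\phi\in\Phi}|\nu_n(\phi)|\le C\{I\sqrt{v/n}+I^2/n\}.
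\]
\end{enumerate}

Facts (E1) and (E2) are due to \citet{Bronshtein1976}; see Corollaries~2.7.9 and 2.7.10 of \citet{VW1996}. Fact (E3) is Lemma~3.4.3 of the same book. In the regression case it is applied to a small multiple of $\epsilon\phi(x)$. A bracket $[\phi_L,\phi_U]$ induces a bracket of pointwise width $|\epsilon|(\phi_U-\phi_L)$. By Assumption (ii), its Bernstein norm after this rescaling is at most $C\|\phi_U-\phi_L\|_{L^2(P)}$.

The rates in the next lemma are known \citep{Dudley1982,KDR2019}. We give a proof because we need the dependence on $v$.

\begin{lem}\label{Lem:sets}
Let $Q$ be a parallelepiped and $F\subset Q$ a Borel set on which $P$ has density at most $v/|Q|$. Then
\[
\EE\sup_{K\text{ convex}}|\nu_n(K\cap F)|\le Cv\gamma(nv).
\]
\end{lem}

\begin{prooftitle}{of Lemma~\ref{Lem:sets}}
Put $m=nv$. The left side is always at most $Cv$, which suffices for $m\le1$. Let $m>1$ and map $Q$ affinely onto the unit cube. By (E1), the indicators of the sets $K\cap F$ have $H(u)\le Cu^{-(d'-1)}$.

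Let $u_*=m^{-1/(d'+1)}$, and choose one member of the class from each bracket of width $u_*\sqrt v$. For this finite subclass,
\[
I\le C\int_0^1\max(u,u_*)^{-(d'-1)/2}du\le C\sqrt m\,\gamma(m).
\]
By (E3), its expected supremum is at most $Cv\gamma(m)$.

Replacing $K$ by its representative changes $\nu_n(K\cap F)$ by at most $|\nu_n|((U\setminus L)\cap F)$, where $(L,U)$ is its bracket. By Bernstein's inequality and a union bound, the expected maximum of this quantity over the brackets is at most
\[
C\{u_*^2v+u_*^{-(d'-1)}/n\}=2Cvm^{-2/(d'+1)}\le Cv\gamma(m).
\]
Adding the two bounds proves the lemma.
\end{prooftitle}

\begin{prooftitle}{of Proposition~\ref{Prop:W}}
For $h\in\mathcal H_n(b)$ we have $h_-=\int_0^1\one_{\{h\le-z\}}dz$, and these sublevel sets meet each piece in a convex set. For $d\le2$, the result thus follows from Lemma~\ref{Lem:sets}.

Let $d=3$. Choose disjoint Borel sets $F_Q\subset Q$, one for each cell, that cover $\Omega$ up to a null set. By \eqref{Eq:cells}, it suffices to show that
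\begin{equation}\label{Eq:cellbound}
\EE\sup_{h\in\mathcal H_n(b)}|\nu_n(h_-\one_{F_Q})|\le C\sqrt{|Q|/n}\,\log(e+1/|Q|).
\end{equation}
Let $v$ be $|Q|$ times an upper bound for the density of $P$. If $Q$ is not large, then $n<|Q|^{-4}$, and \eqref{Eq:cellbound} follows from Lemma~\ref{Lem:sets}.

Let $Q$ be large and put $A=\max(1,b/|Q|)$. Use affine coordinates in which $Q$ is the unit cube. Then $|h|\le A$ on $2Q$, and $h$ is $CA$-Lipschitz on $\frac32Q$. Let $\omega$ be the uniform density on $[-\tau,\tau]^3$, where $\tau=A^{-4}/4$. On $Q$, split
\[
h_-=(h_--h_-*\omega)+h_-*\omega.
\]

The first term is bounded in absolute value by $CA\tau$, so one bracket suffices for $u\ge CA\tau$. For smaller $u$, (E2) gives $H(u)\le C(A/u)^{3/2}$. Hence this class has $I\le1+CA\tau^{1/4}\le C$.

The second term is an average of functions $\one_K*\omega$ with $K\subset\frac32Q$ convex, so it is enough to bound the supremum over such functions. A pair $(L,U)$ from (E1) gives the bracket $[\one_L*\omega,\one_U*\omega]$. Its width has integral at most $\lambda$ and is pointwise at most $\min(1,\lambda\tau^{-3})$. Taking $\lambda=u^2$ or $\lambda=u\tau^{3/2}$ yields
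\[
H(u)\le C\min(u^{-2},\tau^{-3/2}u^{-1}).
\]
Splitting the entropy integral at $u=\tau^{3/2}$ gives $I\le C\log(2A)$.

Apply (E3) to the two classes, each multiplied by $\one_{F_Q}$. Since $n|Q|\ge n^{3/4}$, the terms $I^2/n$ are dominated by the right side of \eqref{Eq:cellbound}. This proves \eqref{Eq:cellbound}.
\end{prooftitle}

\subsection{Appendix II: convex functions that fit the noise}

The test functions below are sums of bumps with disjoint supports, as in standard entropy lower bounds \citep{Bronshtein1976,HW2016}. The idea of combining many scales in a critical dimension goes back to \citet{Dudley1982}.

\medskip
\begin{prooftitle}{of Proposition~\ref{Prop:V}}
Write $\EE_\epsilon$ for expectation given the design. As a function of $(\epsilon_1,\dots,\epsilon_n)$, $V_n$ is $n^{-1/2}$-Lipschitz. Its conditional variance is thus at most $\sigma^2/n$, by the Gaussian Poincar\'e inequality. It therefore suffices to show that $\EE_\epsilon V_n\ge c\lambda_n$ with probability tending to one.

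We index the bumps by dyadic cubes $I\subset[0,1]^m$, with center $z_I$ and side $l_I$. There are two constructions.

\emph{On the unit ball}, take $m=d-1$, $e(z)=(z,1)/|(z,1)|$, and
\[
\psi_I(x)=\chi_I(x)=\max\{\langle x,e(z_I)\rangle-1+\beta l_I^2,\,0\}/(\beta l_I^2).
\]
If the constant $\beta>0$ is small, then $\chi_I(x)>0$ implies that $x/|x|$ lies in the image under $e$ of the interior of $I$. Put $\psi_0=0$ and $q=d+1$.

\emph{On a general domain}, take $m=d$ and choose affine coordinates with $[0,1]^d\subset\Omega$. Fix a smooth $\chi:\RR^d\to[0,1]$ that is supported in $(-1/2,1/2)^d$ and equals $1$ on $[-1/4,1/4]^d$. Let $\chi_I(x)=\chi((x-z_I)/l_I)$ and $\psi_I=l_I^2\chi_I$. Put $\psi_0(x)=C|x|^2$, with $C$ large enough to dominate the Hessians of the $\psi_I$, and put $q=d$.

In both constructions, let $\mathcal I$ be any finite family of cubes with disjoint interiors. The corresponding bumps have disjoint supports, and $\psi_0+\sum_{I\in\mathcal I}\psi_I$ is convex and bounded by a fixed constant. Since $\EE_\epsilon\nu_n(\psi_0)=0$,
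\begin{equation}\label{Eq:select}
\EE_\epsilon V_n\ge c\,\EE_\epsilon\sum_{I\in\mathcal I}\nu_n(\psi_I),
\end{equation}
where $\mathcal I$ may depend on the noise. Also, the sets $\{\chi_I>0\}$ and $\{\chi_I\ge1/2\}$ both have $P$-measure of exact order $l_I^q$.

\emph{Case (C).} Use the first construction with a single side length $l\asymp n^{-1/(d+1)}$. There are $N\asymp n^{(d-1)/(d+1)}$ such cubes. Let $N'$ count those for which $\{\chi_I\ge1/2\}$ contains a design point. Then $\EE N'\ge cN$. The occupancy indicators are negatively correlated, so $\operatorname{Var}N'\le N$. Hence $N'\ge cN$ with probability tending to one. Taking $\mathcal I=\{I:\nu_n(\psi_I)>0\}$ in \eqref{Eq:select} gives
\[
\EE_\epsilon V_n\ge cN'/n\ge cn^{-2/(d+1)}.
\]

\emph{Cases (A) and (B).} Use the first construction for (A) and the second for (B). Let $J=\lfloor\{\log_2n/(4q)\}^{1/2}\rfloor$, and consider the cubes with sides $2^{-jJ}$, $1\le j\le J$. All of them have $l_I^q\ge n^{-1/4}$. By Hoeffding's inequality and a union bound, with probability tending to one, the sets $\{\chi_I>0\}$ and $\{\chi_I\ge1/2\}$ have $\PP_n$-measure of exact order $l_I^q$ for all these cubes. Condition on such a design.

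The standard deviation $s_I$ of $\nu_n(\psi_I)$ is then of order $n^{-1/2}l_I^2$ in case (A), and of order $n^{-1/2}l_I^{2+d/2}$ in case (B). In both cases $s_I\ge cn^{-1/2}l_I^m$. The variables $Z_I=\nu_n(\psi_I)/s_I$ are jointly Gaussian and standard. Suppose that $I'$ strictly contains $I$. By the Cauchy--Schwarz inequality, the correlation $\varrho$ of $Z_I$ and $Z_{I'}$ satisfies
\[
0\le\varrho\le\{\PP_n(\chi_I>0)/\PP_n(\chi_{I'}^2)\}^{1/2}\le C2^{-J}.
\]

Choose $z$ with $\Pr(Z_I>z)=1/(2J)$. Then $z\ge c\sqrt{\log J}$ for large $J$. The derivative of $\Pr(Z_I>z,Z_{I'}>z)$ with respect to $\varrho$ is the bivariate normal density at $(z,z)$ \citep{Plackett1954}. This density is at most $1/\{2\pi(1-\varrho^2)^{1/2}\}$, so
\[
\Pr(Z_I>z,Z_{I'}>z)\le1/(4J^2)+C2^{-J}.
\]
Let $\mathcal I$ consist of the cubes $I$ such that $Z_I>z$ and $Z_{I'}\le z$ for each of the fewer than $J$ cubes $I'$ under consideration that strictly contain $I$. The members of $\mathcal I$ have disjoint interiors. For large $J$,
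\[
\Pr(I\in\mathcal I)\ge\frac1{2J}-J\Big(\frac1{4J^2}+C2^{-J}\Big)\ge\frac1{5J}.
\]
Each of the $J$ levels has $\sum_Il_I^m=1$. Hence \eqref{Eq:select} gives
\[
\EE_\epsilon V_n\ge c\sum_Izs_I\Pr(I\in\mathcal I)\ge czn^{-1/2}\ge c(\log\log n/n)^{1/2},
\]
as required.
\end{prooftitle}

\end{document}
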